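\documentclass[oneside,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Et}{\widetilde{\mathbb{E}}}
\newcommand{\Pt}{\widetilde{\mathbb{P}}}
\newcommand{\Lg}{\mathscr{L}}
\newcommand{\V}{\mathscr{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
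\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\dv}{div}

\title[Basins of attraction and Euler limits]{Relative Entropy Loss Controls All Entropies: Basins of Attraction and Euler Limits for Irreversible Lattice Gases in Dimensions $d\geq 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study irreversible finite-range lattice gases on $\Z^d$, $d\ge3$, which conserve the number of particles and leave a Bernoulli measure invariant. We assume neither attractiveness nor convexity of the flux, and we add no viscosity. We prove that, on the Euler scale, the production of every macroscopic entropy is bounded in total variation by the loss of microscopic relative entropy. This has two applications. First, every translation-invariant ergodic initial measure converges to the Bernoulli measure of the same density. Second, the two-block estimate holds on the Euler scale, for all times and all initial laws, in the directions spanned by the flux. If these directions span $\R^d$, then the density field is tight in $L^1$, and all its limit points are weak solutions of the conservation law with finite entropy production, also after shocks have formed.
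\end{abstract}
\maketitle

\section{Introduction and viscous analogy}

\subsection{Introduction}
The long-time behavior of an interacting particle system raises two questions: which measures can occur as limits, and which initial measure is attracted by which limit? Holley's method \cite{Ho}, which uses relative entropy as a Lyapunov function, addresses the first one. It was carried over to irreversible dynamics by K\"unsch \cite{Ku}, by Jahnel and K\"ulske \cite{JKu}, and by Jahnel and K\"oppl \cite{JK}. The last of these works, which is our starting point, treats irreducible systems with a time-stationary Gibbs measure. It shows that all limit points of translation-invariant trajectories are Gibbs measures.

Systems with a conserved particle number are not irreducible in this sense, and for them the second question is the essential one. A driven lattice gas has one equilibrium $\mu_\rho$ for each density $\rho$, and the entropy method shows only that limit points are mixtures of these. The density is conserved at all finite times, but it is not a continuous function of the configuration. So the method does not prevent the gas from separating into larger and larger regions of different densities. For exclusion processes this scenario has been excluded by duality in the symmetric case \cite[Chapter VIII]{Li}, and by coupling in the one-dimensional asymmetric case \cite{BM}.

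The same difficulty obstructs the derivation of Euler equations. The entropy argument of Guo, Papanicolaou and Varadhan \cite{GPV} shows that at times of order $T$ the density is nearly constant over distances $o(\sqrt T)$. To close the equation $\partial_tu+\dv J(u)=0$ one needs this \emph{two-block estimate} over distances $o(T)$. Yau's method \cite{Ya91} avoids the estimate, but it applies only while the solution is smooth. Beyond shocks, the results of Rezakhanlou \cite{Re} and of Bahadoran, Guiol, Ravishankar and Saada \cite{BGRS} rest on attractiveness. Fritz \cite{Fr} and Fritz and T\'oth \cite{FT} treat non-attractive systems by compensated compactness. They work in one dimension and modify the model by a microscopic viscosity which diverges with the scale. Varadhan's account \cite{Va} of the large deviations of the one-dimensional totally asymmetric exclusion process is also based on microscopic entropy. See the introduction of \cite{ESZ} for a recent summary. We know of no derivation beyond shocks for a non-attractive lattice gas in more than one dimension.

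In this paper we remove this obstacle for $d\ge3$. Theorem~\ref{thm:main} states that the loss of relative entropy bounds the production of \emph{every} entropy of the conservation law. From it we deduce the basins of attraction of all equilibria among translation-invariant measures (Theorem~\ref{thm:basin}), the two-block estimate on the Euler scale (Corollary~\ref{cor:twoblock}), and convergence to weak solutions for all times (Theorem~\ref{thm:euler}). We do not claim that the limiting weak solution is unique. In this generality it need not be the Kruzhkov entropy solution, see Remark~\ref{rem:kruzhkov}. Our proof does not cover $d\le2$, and it requires the equilibria to be product measures.

Several ingredients are borrowed. Multiscale replacement estimates based on the logarithmic Sobolev inequality were developed for diffusive and incompressible limits in $d\ge3$ by Esposito, Marra and Yau \cite{EMY} and Quastel and Yau \cite{QY}; see also Gon\c{c}alves and Jara \cite{GJ}. Lemma~\ref{lem:static} is an estimate of this type. The passage from finite entropy production to compactness is due to Lions, Perthame and Tadmor \cite{LPT}, see also \cite{PS}. Our way of counting bad parabolic cylinders is modeled on partial regularity theory \cite{CKN}, and our way of avoiding them on Lipschitz percolation \cite{DDGHS}. The new idea is to let the size of the averaging block depend on the trajectory, on the space-time point and on the density level under consideration.

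Section~\ref{sec:analogy} explains the mechanism for a viscous conservation law. Section~\ref{sec:results} contains the setting and the results, and Section~\ref{sec:proofs} contains the proofs.

\subsection{Entropy loss for viscous conservation laws}\label{sec:analogy}
Let $u$ be a smooth $(0,1)$-valued solution of $\partial_tu+\dv J(u)=\Delta u$ on a torus. For $S\in C^2[0,1]$ put
\begin{align}\label{eq:qS}
q_S(\rho):=\int_0^\rho S'(v)J'(v)\,dv .
\end{align}
The chain rule gives
\[
\partial_tS(u)+\dv q_S(u)=\Delta S(u)-S''(u)|\nabla u|^2 .
\]
Now consider the physical entropy
\begin{align}\label{eq:s}
s(\rho):=\rho\log(2\rho)+(1-\rho)\log(2-2\rho).
\end{align}
Since $s''\ge4$, the loss of $\int s(u)$ bounds $\iint|\nabla u|^2$. Hence it bounds the $L^1$ norm of $S''(u)|\nabla u|^2$ for all $S$ at once. Bounded loss then leads to compactness on large scales. Vanishing loss forces each level set $\{u>v\}$ to move rigidly with velocity $J'(v)$, and nested sets which move with different velocities are severely constrained.

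For a lattice gas there is no chain rule, and $u$ has to be an average over blocks of some side $\ell$. Suppose that $u$ varies by $A$ across a block. Then the nonlinearity produces entropy at a rate of order $A^3/\ell$ per site, whereas the loss of relative entropy controls only $A^2/\ell^2$. So we need $A\lesssim1/\ell$, and at a shock $\ell$ must be of order one. Away from shocks, $\ell$ must be large in order to suppress the thermal fluctuations, for which $A\approx\ell^{-d/2}$. No single block size works. But if $d\ge3$, then there is room between $\ell^{-d/2}$ and $\ell^{-1}$, and we use this room to choose $\ell$ locally.

\section{Setting and results}\label{sec:results}

\subsection{Lattice gases, flux and relative entropy}
Let $d\geq3$ and $\Omega=\{0,1\}^{\Z^d}$. We write $\tau_x$ for the lattice shifts and $\mu_\rho$ for the Bernoulli measure of density $\rho$. As in \cite{JK} we allow updates in arbitrary finite regions,
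\[
\Lg f(\eta)=\sum_{\Delta\Subset\Z^d}\sum_{\xi_\Delta}c_\Delta(\eta,\xi_\Delta)\,[f(\xi_\Delta\eta_{\Delta^c})-f(\eta)],
\]
and we denote the semigroup by $(P_t)_{t\ge0}$. The following conditions are assumed throughout.

\medskip
\noindent\textbf{Conditions for the rates.}
\begin{enumerate}[\bfseries (R1)]
\item The rates are translation-invariant and of finite range. That is, $c_\Delta=0$ if the diameter of $\Delta$ is large, and each $c_\Delta(\cdot,\xi_\Delta)$ is a local function.
\item Every transition conserves the number of particles.
\item Any two configurations which differ by the exchange of two neighboring sites are joined by a finite sequence of transitions of positive rate and of reversals of such transitions.
\item The measure $\mu_\rho$ is time-stationary for some $\rho\in(0,1)$.
\end{enumerate}

\subsubsection{The flux}
For every transition fix, in a translation-covariant way, a matching between the vacated sites and the newly occupied sites. Let $N_e(dt,x)$ be the point process of displacements from $x$ to $x+e$, where $e$ runs through a finite set. Its intensity is $w_e(\tau_x\eta_t)$ for a local function $w_e$. Put
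\[
\bar w_e(\rho):=\mu_\rho(w_e),\qquad J(\rho):=\sum_e e\,\bar w_e(\rho),\qquad a:=J',\qquad \V:=\operatorname{span}\{J(\rho):0\le\rho\le1\}.
\]
The \emph{flux} $J$ is a polynomial with $J(0)=J(1)=0$.

\subsubsection{The relative entropy loss}
We also run the dynamics on the discrete torus $(\Z/n\Z)^d$, which we view as a subset of $\T_n:=(\R/n\Z)^d$. Distances in space are measured in the maximum norm. Let $H(\nu)\in[0,n^d\log2]$ be the relative entropy of $\nu$ with respect to the uniform measure $\mu$ on the configurations of the torus. If $\nu_t$ is the law at time $t$, the \emph{relative entropy loss per site} on $[0,T]$ is
\[
\eps_T:=n^{-d}\big(H(\nu_0)-H(\nu_T)\big).
\]

\subsubsection{The density field}
Let $\omega$ be the convolution of the indicator of $[-\frac12,\frac12)^d$ with a smooth even probability density supported in $[-\frac12,\frac12]^d$. Put $\omega_\ell=\ell^{-d}\omega(\cdot/\ell)$. For integer $\ell$ we have $\sum_{x\in\Z^d}\omega_\ell(x-y)=1$ for all $y$, and we define
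\[
U_\ell(t,y):=\sum_x\omega_\ell(x-y)\eta_t(x)\in[0,1].
\]
An \emph{Euler sequence} is a sequence of times $T\to\infty$, of torus sizes $n$ with $\liminf n/T>0$, of integers $k\to\infty$ with $k=o(\sqrt T)$, and of arbitrary initial laws. Along such a sequence we write $u:=U_k$ and
\[
W:=(\sqrt T,T-\sqrt T)\times\T_n,\qquad \av{F}:=\frac1{Tn^d}\,\E\int_WF(t,x)\,dt\,dx .
\]

\subsection{Results}

\subsubsection{The entropy production estimate}
\begin{theorem}[Relative entropy loss controls all entropies]\label{thm:main}
There is a constant $C$, depending only on the rates, with the following property. Consider an Euler sequence, put $\eps:=\limsup\eps_T$, and let $S\in C^2[0,1]$ and $\vartheta>0$. Then there are random functions $R:W\to\R\times\V$ and $m:W\to\R$ such that
\begin{align}\label{eq:main}
\partial_tS(u)+\dv q_S(u)=\dv_{t,x}R+m
\end{align}
in the sense of distributions on $W$, and
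\[
\limsup\av{|R|}\le C\|S\|_{C^2}\,\vartheta\sqrt\eps,\qquad
\limsup T\av{|m|}\le C\|S\|_{C^2}\,(\eps+\vartheta^{-2}).
\]
If $\V=\R^d$, then $R$ and $m$ can be chosen such that
\[
\lim\av{|R|}=0,\qquad \limsup T\av{|m|}\le C\|S''\|_\infty\,\eps .
\]
\end{theorem}

The parameter $\vartheta$ accounts for diffusion in the directions perpendicular to $\V$. The proof occupies Sections~\ref{sec:tools} to \ref{sec:mainproof}.

\begin{corollary}[Two-block estimate on the Euler scale]\label{cor:twoblock}
For every Euler sequence,
\[
\lim_{\beta\downarrow0}\ \limsup_{T\to\infty}\ \sup_{y\in\V,\ |y|\le\beta T}\av{|u(t,x+y)-u(t,x)|}=0 .
\]
\end{corollary}

\subsubsection{The attractor property and the basins of attraction}
\begin{theorem}[Convergence to equilibrium]\label{thm:basin}
Let $\nu$ be a translation-invariant probability measure on $\Omega$, and let $\rho(\eta)$ be the spatial density of $\eta$, which exists $\nu$-almost surely. Then
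\[
\nu P_t\to\int\mu_{\rho(\eta)}\,\nu(d\eta)\qquad\text{weakly as }t\to\infty .
\]
In particular, every ergodic $\nu$ of density $\rho$ converges to $\mu_\rho$.
\end{theorem}

No assumption on the flux or on the mixing properties of $\nu$ is made. As far as we know, the result is new even for the asymmetric simple exclusion process in $d\ge3$. It is proved in Section~\ref{sec:basin}.

\subsubsection{The Euler equation beyond shocks}
\begin{theorem}[Convergence to weak solutions]\label{thm:euler}
Assume that $\V=\R^d$. Start the process on $(\Z/n\Z)^d$ from arbitrary laws, and let $u^n(\tau,y):=U_{k_n}(n\tau,ny)$, where $k_n\to\infty$ and $k_n=o(\sqrt n)$.
\begin{enumerate}[i.]
\item The laws of $u^n$ are tight in the strong topology of $L^1_{\rm loc}([0,\infty)\times\T_1)$.
\item If the initial empirical measures converge weakly in probability to a profile $u_0$, then every limit point $u$ is almost surely a weak solution of
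\[
\partial_\tau u+\dv J(u)=0,\qquad u(0,\cdot)=u_0 .
\]
\item For every limit point $u$, the mean entropy $\E\int s(u(\tau,y))\,dy$ agrees for almost all $\tau$ with a non-increasing function $h(\tau)$. For all $S\in C^2[0,1]$ the distribution $\partial_\tau S(u)+\dv q_S(u)$ is almost surely a finite measure, and
\[
\E\,\big|\partial_\tau S(u)+\dv q_S(u)\big|\big((\tau_1,\tau_2)\times\T_1\big)\le C\|S''\|_\infty\big(h(\tau_1)-h(\tau_2)\big).
\]
\end{enumerate}
\end{theorem}

Corollary~\ref{cor:twoblock} and Theorem~\ref{thm:euler} are proved in Section~\ref{sec:euler}.

\begin{remark}\label{rem:examples}
Conditions $\mathbf{(R1)}$, $\mathbf{(R2)}$ and $\mathbf{(R4)}$ are preserved when generators are added. They hold for finite-range asymmetric exclusion processes. They hold for exchanges at any local rate which does not depend on the two exchanged sites. They also hold for the \emph{$p$-step move} along a signed coordinate direction $e$, in which the pattern $1^p0$ becomes $01^p$ at rate one, and whose flux is $p\rho^p(1-\rho)e$. Hence every polynomial flux with $J(0)=J(1)=0$ occurs in our class.
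\end{remark}

\begin{remark}\label{rem:kruzhkov}
In Theorem~\ref{thm:euler} one cannot replace weak solutions by entropy solutions. Let particles jump across the bond $\{x,x+e_1\}$ to the right at rate $g^+$ and to the left at rate $g^-$, where $g=2\eta(x-e_1)+2\eta(x+2e_1)-1$. The sum of $g\cdot(\eta(x)-\eta(x+e_1))$ over $x$ telescopes, so $\mathbf{(R4)}$ holds, and $J_1(\rho)=\rho(1-\rho)(4\rho-1)$. In each direction $e_i$, $i\geq2$, add symmetric exchanges and the $(i+1)$-step move. Then $\mathbf{(R3)}$ holds and $\V=\R^d$. The configuration $\mathbf 1\{x_1\ge0\}$ is frozen. On the torus, by finite speed of propagation, the limit therefore has a standing jump from $0$ to $1$ for small times. This jump produces the entropy $(u-v)^+$ at rate $-J_1(v)$, which is positive for $0<v<1/4$.
\end{remark}

\section{Proofs}\label{sec:proofs}

\subsection{Proof strategy}
It suffices to treat the entropies $(u-v)^+$ and to integrate over the level $v$. The production of $(u-v)^+$ is the flux of particles, relative to the equilibrium $\mu_v$, through a space-time surface which separates $\{u>v\}$ from $\{u<v\}$. Since particles are conserved, we are free to deform this surface on small scales.

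We work with cylinders of width $\ell$ and duration $\ell^2$ which move with the characteristic velocity $a(v)$, and with the threshold
\begin{align}\label{eq:delta}
\delta_\ell:=\ell^{1/4-d/2},\qquad\text{so that}\qquad \delta_\ell^2\ell^d=\ell^{1/2}\quad\text{and}\quad \ell\delta_\ell\le\ell^{-1/4}.
\end{align}
Roughly speaking, a cylinder is \emph{quiet} if the density in it stays within $\delta_\ell$ of $v$. It is \emph{active} if it meets the level $v$ without being quiet. The flux through a quiet cylinder is $O(\delta_\ell\ell^d)$, and the cylinder is quiet only for a range of levels of length $O(\delta_\ell)$. So it contributes $O(\ell^{1/2})$ in total. In Section~\ref{sec:active} we show that each active cylinder costs $\ell^{1/2}$ units of relative entropy loss, and that these costs add up over all positions, levels and scales. In Section~\ref{sec:surface} we refine the scale around active cylinders and obtain a surface which runs through quiet cylinders and microscopic ones only.

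From now on we fix an Euler sequence and take $T$ large. The constants $c,C>0$, and those implicit in $\lesssim$, depend only on the rates.

\subsection{Exponential estimates and local equilibrium}\label{sec:tools}
For a law $\nu=f\mu$ on the torus let
\[
D_x(\nu):=\sum_{y\sim x}\mu\Big(\big(\sqrt{f(\eta^{xy})}-\sqrt{f(\eta)}\big)^2\Big),\qquad D_\Lambda:=\sum_{x\in\Lambda}D_x,\qquad D:=\sum_xD_x ,
\]
where $\eta^{xy}$ is obtained by exchanging the neighbors $x$ and $y$.

The measure $\mu$ is time-stationary for large $n$. This is the product case of the oscillation equations of \cite{Ku,JK}, and it can be seen as follows. Attach each transition to a site. Let $g_x(\eta)$ be the total rate of the transitions at $x$ out of $\eta$, minus the total rate of those into $\eta$. By $\mathbf{(R2)}$ and $\mathbf{(R4)}$ we have $\mu_\rho(g_x)=0$ and $\sum_x\mu_\rho(fg_x)=0$ for all local $f$. Expand $g_0$ in the orthogonal basis $\prod_{y\in A}(\eta(y)-\rho)$. The coefficients then sum to zero over the translates of each $A$. Hence $\sum_xg_x=0$ on every large torus, which is the claim.

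By compactness, the sequences in $\mathbf{(R3)}$ can be chosen with bounded length and within bounded distance of the exchanged sites. The usual comparison of Dirichlet forms and the entropy inequality \cite[Appendix 1]{KL} give
\begin{align}\label{eq:dirichlet}
D(\nu)\lesssim-\mu(\sqrt f\Lg\sqrt f),\qquad \int_0^TD(\nu_t)\,dt\lesssim n^d\eps_T .
\end{align}

Write $\nu_t=f_t\mu$, and let $\P^{\rm eq}$ be the law of the process started from $\mu$. We use the sub-probability measure
\[
\Pt:=\sqrt{f_0(\eta_0)f_T(\eta_T)}\;\P^{\rm eq}
\]
on trajectories. It converts exponential estimates into bounds by the entropy \emph{loss}.

\begin{lemma}\label{lem:exp}
\begin{enumerate}[i.]
\item Every integrable functional $X$ of the trajectory on $[0,T]$ satisfies $\E X\le\frac12n^d\eps_T+\log\Et e^X$.
\item Let $b_e(t,x)$ be deterministic with $|b_e|\le1$, and put
\[
M(b):=\sum_{e,x}\int_0^Tb_e(t,x)\,[N_e(dt,x)-w_e(\tau_x\eta_t)\,dt].
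\]
Then for all deterministic bounded $G_t(\eta)$,
\[
\log\Et\exp\Big(M(b)+\int_0^TG_t(\eta_t)\,dt\Big)\le\int_0^T\Big(C\sum_{e,x}b_e(t,x)^2+\sup_\nu\big[\nu(G_t)-cD(\nu)\big]\Big)dt .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Ad i.:} Apply Jensen's inequality under $\P=f_0(\eta_0)\P^{\rm eq}$ to the exponential of $X+\frac12\log f_T(\eta_T)-\frac12\log f_0(\eta_0)$.

\textit{Ad ii.:} The expectation is a matrix element of a Feynman--Kac propagator between the unit vectors $\sqrt{f_0}$ and $\sqrt{f_T}$ of $L^2(\mu)$. By Gronwall's lemma it suffices to bound the quadratic form of its generator on unit vectors $g\ge0$. Suppose that a transition $\eta\to\eta'$ has rate $r$ and makes $M(b)$ jump by $\beta$. Then this form equals
\[
\mu(g\Lg g)+\mu(G_tg^2)+\sum\mu\Big(r\,(e^\beta-1)g(\eta)\big(g(\eta')-g(\eta)\big)+r\,(e^\beta-1-\beta)g(\eta)^2\Big),
\]
where the sum runs over the transitions. By stationarity, $-2\mu(g\Lg g)=\sum\mu(r\,(g(\eta')-g(\eta))^2)$. Since $\beta$ is bounded, the sum in the display is at most $-\frac12\mu(g\Lg g)+C\sum_{e,x}b_e(t,x)^2$. Now use \eqref{eq:dirichlet}.
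\end{proof}

Let $B$ be a lattice cube of side $r$ with particle density $u_B$. By the \emph{canonical measures} of $B$ we mean $\mu$ conditioned on $u_B$ and on the configuration outside $B$. A function is \emph{centered} if it has mean zero under all of them. We use Yau's logarithmic Sobolev inequality for the exclusion process \cite{Ya97}: the conditional relative entropy of any $\nu$ with respect to the canonical measures of $B$ is at most $Cr^2D_B(\nu)$.

Call $Z$ a \emph{fluctuation} of $B$ if it is centered and changes by $O(r^{-d/2})$ when two sites of $B$ are exchanged. By Azuma's inequality for random permutations, $Z$ is sub-Gaussian with bounded constant under each canonical measure. The entropy inequality therefore gives
\begin{align}\label{eq:lsi1}
\nu(Z^2)\lesssim1+r^2D_B,\qquad |\nu(gZ)|\lesssim r\sqrt{\nu(g^2)D_B},
\end{align}
where $g$ is any function of $u_B$ and of the configuration outside $B$. Suppose next that $Y$ is centered and that $|Y|\lesssim1+\sum Z_i^2$ for boundedly many fluctuations $Z_i$. Then its canonical log-Laplace transform is $O(\lambda^2)$ for $|\lambda|\le c$, and so
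\begin{align}\label{eq:lsi2}
|\nu(Y)|\lesssim r\sqrt{D_B}+r^2D_B .
\end{align}

The first consequences are classical, compare \cite{KL} and, for the last one, \cite{Ko}. For an integer $\sigma$ let $\kappa_\sigma(t,x)$ be the product of $\omega_\sigma(x)$ and a smooth even probability density in $t$ which is rescaled to $[-\sigma,\sigma]$. We view $\eta$ and $N_e$ as measures on space-time which are carried by the lattice sites.

\begin{lemma}[Below the diffusive scale]\label{lem:classical}
\begin{enumerate}[i.]
\item If $\ell,\ell',|y|\le r=O(\sqrt T)$, then
\[
\av{|U_\ell(t,x+y)-U_{\ell'}(t,x)|}\lesssim\min(\ell,\ell')^{-1}+r\sqrt{\eps_T/T}.
\]
\item If $\sigma\to\infty$ and $\sigma=o(\sqrt T)$, then the following quantities tend to zero, where $z$ is a space-time shift:
\[
\sup_{|z|\le3\sigma}\av{|u(\cdot+z)-u|},\qquad\av{|\eta*\kappa_\sigma-u|},\qquad\av{|N_e*\kappa_\sigma-\bar w_e(u)|}.
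\]
\item We have $\frac1{Tn^d}\int_0^T\big|H(\nu_t)-\E\int s(u(t,x))\,dx\big|\,dt\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Ad i.:} Two averages whose scales are comparable to $\ell$, and whose centers are at distance $O(\ell)$, differ by $\ell^{-d/2}$ times a fluctuation. By \eqref{eq:dirichlet} and \eqref{eq:lsi1}, their mean distance is $O(\ell^{-d/2}+\ell\sqrt{\eps_T/T})$. Sum this over dyadic scales up to $r$.

\textit{Ad ii.:} Since the rates are bounded, a time shift by at most $3\sigma$ changes $U_r$ by $O(\sigma/r)$ in the mean. Choosing $\sigma\ll r\ll\sqrt T$ and using i.\ gives the first two claims. For the third, the martingale part of $N_e*\kappa_\sigma$ has variance $O(\sigma^{-d-1})$. Let $B$ be a cube of side $3\sigma$ around $y$. Then $\sum_x\omega_\sigma(x-y)w_e(\tau_x\eta)$ equals $\bar w_e(u_B)+O(\sigma^{-d})$ plus $\sigma^{-d/2}$ times a fluctuation. The same holds with $\eta(x)$ in place of $w_e(\tau_x\eta)$. So the claim follows from \eqref{eq:lsi1} and the first two claims.

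\textit{Ad iii.:} Cover all but $O(kn^{d-1})$ sites by disjoint cubes $B$ of side $k$. Consider the joint law of the densities $u_B$ and of the remaining sites. By Stirling's formula its relative entropy is $\sum_B|B|\,\nu_t(s(u_B))+o(n^d)$. By tensorization, the remaining conditional relative entropy is at most $Ck^2D(\nu_t)$. Finally, $u_B$ may be replaced by $u$ as in i.
\end{proof}

The next lemma is the first place where we need $d\ge3$. Let $B(x,r)$ denote the set of sites within distance $r$ of $x$, and put
\[
\mathcal M_x:=\sum_{r=2^j\le n}r^{-(d+1)/2}\sqrt{D_{B(x,r)}}.
\]
By the triangle inequality in $\ell^2$, and since $d\ge3$, we have for every cube $B$ of side $r\le n/2$
\begin{align}\label{eq:M}
\sum_x\mathcal M_x^2\lesssim D,\qquad r\sqrt{D_B}\le r^{(d-1)/2}\sqrt{D_B}\lesssim\sum_{x\in B}\mathcal M_x .
\end{align}

\begin{lemma}[Replacement lemma]\label{lem:static}
There is a constant $C_0$ with the following property. Let $\ell\le\sqrt T$ and $y\in\T_n$, and write $U=U_\ell(y)$. Let $b$ vanish outside $B(y,300\ell)$ and satisfy $|b|\le1$ and $|\nabla b|\le1/\ell$. Then each of the functions
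\begin{align*}
F^e_1(b)&:=\sum_xb(x)\big[w_e(\tau_x\eta)-\bar w_e(U)-\bar w_e'(U)(\eta(x)-U)\big],\\
F_2(b)&:=\ell^{-1}\sum_xb(x)(\eta(x)-U),\qquad F_3(b):=\ell^{-d}\Big(\sum_xb(x)(\eta(x)-U)\Big)^2
\end{align*}
satisfies, for every law $\nu$ and with $\Lambda=B(y,C_0\ell)$,
\[
|\nu(F)|\lesssim1+\ell^2D_\Lambda+\sum_{x\in\Lambda}\mathcal M_x .
\]
\end{lemma}

\begin{proof}
The function $F_3$ is the square of a fluctuation, so \eqref{eq:lsi1} applies. The function $\ell F_2$ is linear in $\eta$. Its coefficients are bounded, sum to zero, and vanish outside a cube of side $O(\ell)$. Averaging them along one coordinate after another shows that $F_2$ is a sum of differences $\eta(x)-\eta(x')$ over the bonds of this cube, with bounded coefficients. The claim for $F_2$ follows from $|\nu(\eta(x)-\eta(x'))|\lesssim\sqrt{D_x}\le\mathcal M_x$.

For $F_1^e$ we drop the index $e$. We split the sum into residue classes modulo a large fixed integer $r_0$ and treat one class. Choose a cube $B_*\subset\Lambda$ of side $2^jr_0\asymp\ell$ and subdivide it dyadically down to side $r_0$. We position it so that each non-zero summand depends, apart from $U$, on one of the smallest subcubes only. Replacing $U$ by $U_*:=u_{B_*}$ changes the sum by at most a constant times the squares of two fluctuations. So it remains to estimate $F=\sum b(x)\Phi_x$, where the sum runs over the class and
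\[
\Phi_x:=w(\tau_x\eta)-\bar w(U_*)-\bar w'(U_*)(\eta(x)-U_*).
\]
Put $\Phi(\rho):=\bar w(\rho)-\bar w(U_*)-\bar w'(U_*)(\rho-U_*)$.

Let $F^{(r)}$ be the conditional expectation of $F$ under $\mu$, given the densities of all subcubes $B$ of side $r$. Let $\beta_B$ be the sum of $b$ over the sites of the class in $B$. Then
\[
F^{(r)}=\sum_B\beta_B\Phi^{(r)}(u_B),\qquad\text{where }\Phi^{(r)}=\Phi+O(r^{-d}).
\]
On the largest scale we have $F^{(r)}=O(1)$, because $\Phi(U_*)=0$. The difference $F-F^{(r_0)}$ is a sum of bounded centered terms, one for each smallest cube. It is covered by \eqref{eq:lsi2} and \eqref{eq:M}.

The difference $F^{(r/2)}-F^{(r)}$ is a sum of centered terms, one for each cube $B$ of side $r$. Let $B'$ run through the $2^d$ children of $B$. By Taylor's formula, the term of $B$ equals
\begin{align}\label{eq:taylor}
\Phi'(u_B)\sum_{B'}(\beta_{B'}-2^{-d}\beta_B)(u_{B'}-u_B)+Y_B ,
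\end{align}
where $Y_B$ is centered and $|Y_B|\lesssim1+r^d\sum_{B'}(u_{B'}-u_B)^2$. By \eqref{eq:lsi2}, we have $|\nu(Y_B)|\lesssim r^{(d-1)/2}\sqrt{D_B}+r^2D_B$. By the definition of $\mathcal M_x$, the sum of these bounds over $B$ and $r$ is $O(\sum_{x\in\Lambda}\mathcal M_x+\ell^2D_\Lambda)$.

For the first term in \eqref{eq:taylor}, note that $|\beta_{B'}-2^{-d}\beta_B|\lesssim r^{d+1}/\ell$ and $|\Phi'(u_B)|\lesssim|u_B-U_*|$. By \eqref{eq:lsi1}, its expectation is at most a constant times
\[
\frac{r^2}{\ell}\Big(r^d\,\nu\big((u_B-U_*)^2\big)D_B\Big)^{1/2}.
\]
Decomposing $u_B-U_*$ into its orthogonal dyadic increments and using \eqref{eq:lsi1} once more, we find $\sum_Br^d\nu((u_B-U_*)^2)\lesssim(\ell/r)^d+\ell^2D_{B_*}$. By the Cauchy--Schwarz inequality, the sum over $B$ is therefore at most a constant times
\[
r^{2-d/2}\ell^{d/2-1}\sqrt{D_{B_*}}+r^2D_{B_*}.
\]
Since $r^{2-d/2}\le r^{1/2}$, summation over $r$ gives $O(\ell^{(d-1)/2}\sqrt{D_{B_*}}+\ell^2D_{B_*})$. We conclude with \eqref{eq:M}.
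\end{proof}

\subsection{The cost of active cylinders}\label{sec:active}
Let $L$ be the largest power of two with $L^{d+5/4}\le T$. Then $L^2\le T^{8/17}=o(\sqrt T)$. We put
\[
\bar\eps:=\eps_T+L^{-1/4}.
\]
A \emph{scale} is a power of two $\ell\in[\ell_*,L]$. Here $\ell_*$ is a large power of two which depends only on the rates. The constants in this subsection do not depend on $\ell_*$.

A \emph{cylinder} $Q$ of scale $\ell=\ell_Q$ consists of a level $v_Q\in\delta_\ell\Z\cap[0,1]$ and a center $(t_Q,x_Q)$. We require that $t_Q\in\ell^2\Z$, that $x_Q$ belongs to a fixed maximal $\ell$-separated subset of $\T_n$, and that
\[
I_Q:=[t_Q-10^4\ell^2,t_Q+10^4\ell^2]\subset[0,T].
\]
The \emph{axis} of $Q$ is $x_Q(t):=x_Q+a(v_Q)(t-t_Q)$, and we write $U(t):=U_\ell(t,x_Q(t))$. For a function $b(\tau,y)$ on $\R\times\R^d$ we set
\[
b^Q(t,x):=b\big((t-t_Q)/\ell^2,(x-x_Q(t))/\ell\big).
\]

Let $\cB$ be the set of functions $b$ with $\|b\|_{C^{d+3}}\le1$ which vanish for $|y|\ge200$. We reduce $\cB$ to a countable family. Take a smooth cutoff $\chi(y)\geq0$ which equals one for $|y|\le200$ and vanishes for $|y|\ge300$. Expand $b$, multiplied by a cutoff in time, in a real Fourier series on a large cube, and multiply the series by $\chi$. This gives
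\begin{align}\label{eq:fourier}
b=\sum_j\alpha_jb_j\quad\text{for }|\tau|\le10^4,\qquad\text{with }|\alpha_j|\lesssim p_j .
\end{align}
Here $b_j$ is $\chi$ times the Fourier mode $j\in\Z^{d+1}$, divided by $C(1+|j|)$, and $p_j\propto(1+|j|)^{-d-2}$ is a probability vector. We have $\|b_j\|_{C^1}\le1$ and $|b_j|\le b_0$.

For an interval $I\subset I_Q$ define
\begin{align*}
Y_e(b,I)&:=\sum_x\int_Ib^Q(t,x)\Big[N_e(dt,x)-\big(\bar w_e(U(t))+\bar w_e'(U(t))(\eta_t(x)-U(t))\big)dt\Big],\\
X_Q(I)&:=\sum_jp_j\Big(\sum_e|Y_e(b_j,I)|+\Big|\int_IF_2(b_j^Q)\,dt\Big|+\int_IF_3(b_j^Q)\,dt\Big),
\end{align*}
where $F_2$ and $F_3$ are evaluated at $\eta_t$ with $y=x_Q(t)$. By \eqref{eq:fourier}, the three functionals in the bracket are $O(X_Q(I))$ for every $b\in\cB$. A Taylor expansion of $\bar w_e$ then shows that, for all $b\in\cB$ and $v\in[0,1]$,
\begin{align}\label{eq:current}
\Big|\sum_x\int_Ib^Q\,N_e^v(dt,x)\Big|\lesssim X_Q(I)+\ell^d\int_I(U(t)-v)^2\,dt,
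\end{align}
where
\[
N^v_e(dt,x):=N_e(dt,x)-\big(\bar w_e(v)+\bar w_e'(v)(\eta_t(x)-v)\big)dt .
\]

Let $\cG$ be the set of functions $g(y)$ with $\|g\|_{C^{d+5}}\le1$ which vanish for $|y|\geq100$. We measure the distance of the profile from the level, and its oscillation, by
\begin{gather*}
\pi_t(g):=\ell^{-d}\sum_xg^Q(t,x)(\eta_t(x)-v_Q),\qquad A(t):=\|\pi_t\|:=\sup_{g\in\cG}|\pi_t(g)|,\\
A^\circ(t):=\sup_{g\in\cG}\ \ell^{-d}\Big|\sum_xg^Q(t,x)(\eta_t(x)-U(t))\Big| .
\end{gather*}
The jumps of $\pi_t$ and of $U(t)$ have size $O(\ell^{-d-1})$, which is much smaller than $\delta_\ell$. For $\ell'\in\{\ell/2,\ell,2\ell\}$ and $|y-x_Q(t)|\le95\ell$ we have
\begin{align}\label{eq:A}
|U_{\ell'}(t,y)-v_Q|\lesssim A(t)\lesssim|U(t)-v_Q|+A^\circ(t),\qquad|U_{\ell'}(t,y)-U(t)|\lesssim A^\circ(t).
\end{align}

\begin{definition}
A cylinder $Q$ of scale $\ell$ is \emph{critical} if there is a $v$ with $|v-v_Q|\le\delta_\ell$ such that the numbers
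\[
U_{\ell'}(t,y)-v,\qquad \ell'\in\{\ell/2,\ell,2\ell\},\quad t\in I_Q,\quad|y-x_Q(t)|\le95\ell,
\]
include both a positive and a non-positive one.
\end{definition}

If $Q$ is critical, then by \eqref{eq:A} either $|U(t)-v|\lesssim A^\circ(t)$ at some time, or $U(t)-v$ changes sign. In both cases there is a time $t_1\in I_Q$ with
\begin{align}\label{eq:critical}
A(t_1)\le C_1(\delta_\ell+A^\circ(t_1)).
\end{align}
We fix this constant $C_1\geq1$.

\begin{definition}
The cylinder $Q$ is \emph{quiet} if $\sup_{I_Q}A\le4C_1\delta_\ell$ and $X_Q(I_Q)\le\delta_\ell\ell^{d+1}$. It is \emph{active} if it is critical and not quiet.
\end{definition}

Cylinders with many different levels can be active in the same place. The next lemma will allow us to add their costs nevertheless.

\begin{lemma}[Witness lemma]\label{lem:witness}
If $Q$ is active, then there is an interval $I\subset I_Q$ with endpoints in $\ell^{-d}\Z$ such that
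\[
X_Q(I)\ge c\,\ell^{d+1}\big(\delta_\ell+\sup\nolimits_IA\big).
\]
\end{lemma}

\begin{proof}
Write $v=v_Q$ and $\nabla_ef=f(\cdot+e)-f$. Since $\sum_x\nabla_eg^Q=0$, conservation of particles gives
\[
\ell^d\,d\pi_t(g)=\sum_{e,x}\nabla_eg^Q\,N_e^v(dt,x)+\sum_x(\eta_t(x)-v)\Big[\sum_e\bar w_e'(v)\nabla_eg^Q-a(v)\cdot\nabla g^Q\Big]dt .
\]
As $a=\sum_ee\,\bar w'_e$, the bracket has the form $\ell^{-2}\tilde g^Q$, where $\tilde g\in C\cB$ has integral zero. In particular $\sum_x\tilde g^Q=O(\ell^{d-1})$. We use \eqref{eq:current} for the first term and $F_2$ for the second. For every interval $I\subset I_Q$ with endpoints $t,t'$ this yields
\begin{align}\label{eq:change}
\ell^{d+1}\|\pi_t-\pi_{t'}\|\lesssim X_Q(I)+\ell^d|I|\sup\nolimits_IA^2+\ell^d\sup\nolimits_IA .
\end{align}

Take $t_1$ from \eqref{eq:critical} and let $A_*:=\max(A(t_1),2C_1\delta_\ell)$. We speak of the \emph{steep} case if $A_*>2C_1\delta_\ell$, and of the \emph{flat} case otherwise. In the steep case $A^\circ(t_1)\ge A_*/(2C_1)$. So there are a constant $c_1\in(0,1)$ and a single $g\in\cG$ such that
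\begin{align}\label{eq:steep}
\ell^{-d}\sum_xg^Q(t,x)(\eta_t(x)-U(t))\ge cA_*\qquad\text{whenever }\|\pi_t-\pi_{t_1}\|\le c_1A_* .
\end{align}
Indeed, the left-hand side equals $\pi_t(g)-\pi_t(\omega)(\int g+O(1/\ell))$.

We claim that some interval $I$ satisfies
\begin{align}\label{eq:claim}
\sup\nolimits_IA\le2A_*\qquad\text{and}\qquad X_Q(I)\gtrsim A_*\ell^{d+1}.
\end{align}
Suppose first that $\|\pi_t-\pi_{t_1}\|\le c_1A_*$ on all of $I_Q$, and take $I=I_Q$. In the flat case, \eqref{eq:claim} holds because $Q$ is not quiet. In the steep case it follows from \eqref{eq:steep} and the term $F_2$ in $X_Q$.

Otherwise, since the jumps of $\pi$ are small, there is an interval $I$ with endpoints $t_1$ and $t_2$ such that $\|\pi_t-\pi_{t_1}\|\le c_1A_*$ on $I$ and $\|\pi_{t_2}-\pi_{t_1}\|\ge c_1A_*/2$. For large $\ell_*$, the estimate \eqref{eq:change} gives
\[
A_*\ell^{d+1}\lesssim X_Q(I)+\ell^d|I|A_*^2 .
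\]
In the flat case the last term is $O(\ell\delta_\ell\cdot A_*\ell^{d+1})$, and it can be absorbed by \eqref{eq:delta}. In the steep case it is $O(X_Q(I))$, by \eqref{eq:steep} and the term $F_3$ in $X_Q$. This proves \eqref{eq:claim}.

It remains to adjust the endpoints. For a cell $I_0$ of the mesh $\ell^{-d}\Z$ let $\cN:=\sum_{e,x}\int_{I_0}b_0^Q\,N_e(dt,x)$. Then $X_Q(I_0)\geq c\cN-C$, every subinterval of $I_0$ has $X_Q\lesssim\cN+1$, and $A$ varies by $O(\ell^{-d-1}(\cN+1))$ on $I_0$. Let $c_2$ be a small constant. If $\cN\ge c_2A_*\ell^{d+1}$ for some cell which meets $I$, then this cell has the asserted property. If not, the union of the cells which meet $I$ has it.
\end{proof}

For a set $\cS$ of cylinders let $\|\cS\|:=\sum_{Q\in\cS}\ell_Q^{1/2}$.

\begin{proposition}[The costs add up]\label{prop:cost}
There is $c_3>0$ such that, if $\ell_*$ is large, every set $\cS$ of cylinders satisfies
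\[
\Pt(\text{all }Q\in\cS\text{ are active})\le e^{-2c_3\|\cS\|}.
\]
\end{proposition}

\begin{proof}
Suppose that all $Q\in\cS$ are active. Let $I(Q)$ be the interval from Lemma~\ref{lem:witness}, and let $\theta_Q$ be $\delta_\ell/(\delta_\ell+\sup_{I(Q)}A)$, rounded down to a power of two. Put $\psi_\ell:=\delta_\ell/\ell$. Then $\delta_\ell\lesssim\theta_Q\le1$ and
\begin{align}\label{eq:gain}
\theta_Q\psi_{\ell_Q}X_Q(I(Q))\ge c\,\ell_Q^{1/2}.
\end{align}
Consider the tubes $\mathcal T_Q:=\{(t,x):t\in I(Q),\ |x-x_Q(t)|\le C_0\ell_Q\}$. We claim that for all $(t,x)$, $\ell$ and $\theta\le1$,
\begin{align}\label{eq:overlap}
\#\{Q\in\cS:\ \ell_Q=\ell,\ \theta_Q\ge\theta,\ (t,x)\in\mathcal T_Q\}\le C/\theta .
\end{align}
Indeed, for such $Q$ the point $x_Q(t)$ lies within distance $\ell$ of one of boundedly many points $y$. By \eqref{eq:A} we have $|v_Q-U_\ell(t,y)|\lesssim\delta_\ell/\theta$. This leaves $O(1/\theta)$ levels, and boundedly many cylinders for each level.

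There are at most $\ell_Q^C$ possible values of $(I(Q),\theta_Q)$. We take a union bound, and fix deterministic values which satisfy \eqref{eq:overlap}. At a given point, let $n_\ell\lesssim1/\delta_\ell$ be the number of tubes of scale $\ell$ which contain it. By \eqref{eq:overlap}, the sum of their weights $\theta_Q$ is $O(\log(1+n_\ell))$. Together with \eqref{eq:delta} this shows that
\begin{align}\label{eq:small}
\sum_Q\theta_Q\psi_{\ell_Q}\ell_Q^2\,\mathbf 1_{\mathcal T_Q}\lesssim\sum_\ell\ell^{-1/4}\log\ell\lesssim1 .
\end{align}
Put $\Psi:=\sum_Q\theta_Q\psi_{\ell_Q}\mathbf 1_{\mathcal T_Q}$ and $\Psi_*:=\max_\ell\psi_\ell\sqrt{n_\ell}$. Since the $\psi_\ell$ form a geometric sequence,
\[
\Psi\lesssim\sum_\ell\psi_\ell n_\ell^{1/4}\le\Psi_*^{1/2}\sum_{\ell:\,n_\ell>0}\psi_\ell^{1/2}\lesssim\Psi_* .
\]
Hence $\Psi^2\lesssim\sum_Q\psi_{\ell_Q}^2\mathbf 1_{\mathcal T_Q}$, and
\begin{align}\label{eq:Psi}
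\int_0^T\sum_x\Psi^2\,dt\lesssim\sum_Q\psi_{\ell_Q}^2\ell_Q^{d+2}=\|\cS\| .
\end{align}

We now estimate $\Et\exp(\beta\sum_Q\theta_Q\psi_{\ell_Q}X_Q(I(Q)))$ for small $\beta>0$. By convexity of the exponential, we may replace each $X_Q$ by a constant times one of its terms. At the price of a factor $2$ per cylinder, we may then replace the absolute value by a fixed sign. Each $Y_e$ is a martingale term plus the time integral of $F_1^e$. So Lemma~\ref{lem:exp}.ii applies with $|b_e|\le C\beta\Psi$. By Lemma~\ref{lem:static} and \eqref{eq:small}, the corresponding function $G_t$ satisfies
\[
\nu(G_t)\le C\beta\Big(\sum_Q\psi_{\ell_Q}\mathbf 1_{I(Q)}(t)+D(\nu)+\sum_x\Psi(t,x)\mathcal M_x\Big).
\]
For small $\beta$, the first inequality in \eqref{eq:M} gives
\[
\nu(G_t)-cD(\nu)\le C\sum_Q\psi_{\ell_Q}\mathbf 1_{I(Q)}(t)+C\beta^2\sum_x\Psi(t,x)^2 .
\]
By \eqref{eq:Psi} and $\psi_\ell\ell^2\le1$, the exponential moment is at most $\exp(C\#\cS+C\beta^2\|\cS\|)$. With \eqref{eq:gain}, the probability in question is at most
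\[
\prod_{Q\in\cS}\ell_Q^C\exp\big(-(c\beta-C\beta^2)\ell_Q^{1/2}\big).
\]
Choose first $\beta$ small and then $\ell_*$ large.
\end{proof}

\subsection{Construction of the separating surfaces}\label{sec:surface}
Even in equilibrium, active cylinders of bounded scale have positive density in space-time. We cannot afford to avoid all of them, and we avoid only those which are connected to the top scale.

Fix $v\in[0,1]$. A \emph{$v$-cylinder} is a cylinder with $v_Q\le v<v_Q+\delta_{\ell_Q}$. We use the metric
\[
d_v\big((t,x),(t',x')\big):=\max\big(|t-t'|^{1/2},\,|x-x'-a(v)(t-t')|\big).
\]
Distances to a cylinder are measured from its center. Since $\ell\delta_\ell$ is small, the $d_v$-ball of radius $90\ell$ around a $v$-cylinder $Q$ of scale $\ell$ is contained in its \emph{body} $\{t\in I_Q,\ |x-x_Q(t)|\le95\ell\}$.

A \emph{$v$-chain} is a sequence $Q_0,\dots,Q_p$ of distinct active $v$-cylinders such that
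\[
\ell_{Q_0}=L,\qquad\ell_{Q_{i-1}}\le2\ell_{Q_i},\qquad d_v(Q_{i-1},Q_i)\le30\,\ell_{Q_i}.
\]
Let $\cR_v$ be the set of cylinders which lie on a $v$-chain, and let $\cR:=\bigcup_v\cR_v$.

\begin{lemma}\label{lem:chains}
\begin{enumerate}[i.]
\item We have $\E\|\cR\|\lesssim n^d\bar\eps$.
\item Let $\ell$ be a scale, and let $Q\in\cR_v$ with $\ell_Q\le2\ell$. Then the cylinders of $\cR_v$ which have scale at most $2\ell$ and lie within distance $30\ell$ of $Q$ have scales which add up to at least $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Ad i.:} Say that $Q'$ \emph{follows} $Q$ if the Euclidean distance between their centers is at most $C\ell_{Q'}^2$. Call a set of cylinders \emph{rooted} if each of its elements can be reached from an element of scale $L$ by such steps within the set. For suitable $C$, the sets $\cR$ and $\cR_v$ are rooted.

At most $\ell^C$ cylinders of scale $\ell$ follow a given one. Give each cylinder the weight $\exp(-c_3\ell_Q^{1/2})$. For large $\ell_*$, the followers of any cylinder then have total weight at most $1/4$. Since $e^{2/4}\le2$, induction on the depth shows that the total weight of all trees of descendants of a given cylinder is at most $2$. The number of cylinders of scale $L$ is at most $n^dT^C$. For large $T$ we obtain
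\begin{align}\label{eq:rooted}
\sum_{\cS\text{ rooted}}e^{-c_3\|\cS\|}\le\exp\big(2n^dT^Ce^{-c_3\sqrt L}\big)\le\exp(n^d/T).
\end{align}
By Proposition~\ref{prop:cost}, the left-hand side bounds $\Et e^{c_3\|\cR\|}$. Now apply Lemma~\ref{lem:exp}.i.

\textit{Ad ii.:} Take a $v$-chain which ends at $Q$, and take its shortest final segment whose scales add up to at least $\ell$. Without its first element, the scales of this segment add up to less than $\ell$. By the definition of a chain, all elements of the segment have scale at most $2\ell$ and lie within distance $30\ell$ of $Q$.
\end{proof}

From now on $\ell_*$ is fixed. A function is \emph{smooth on scale $\ell$} if its derivatives in the coordinates $(t/\ell^2,(x-a(v)t)/\ell)$ are bounded by constants. We only consider times in $[\frac12\sqrt T,T-\frac12\sqrt T]$. Since $L^2=o(\sqrt T)$, each such point lies within distance $\ell$ of a $v$-cylinder of scale $\ell$.

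For every scale fix a partition of unity $(\chi_Q)$, indexed by the $v$-cylinders of that scale. We choose $\chi_Q$ smooth on scale $\ell$ and supported within distance $2\ell$ of $Q$. The function
\[
\iota_\ell:=\sum_{Q:\,\ell_Q=\ell}\mathbf 1\{U_\ell(t_Q,x_Q)>v\}\,\chi_Q
\]
is a smooth version of the indicator of $\{U_\ell>v\}$.

Next, consider the cylinders of $\cR_v$ of scale at most $\ell$. Mollify the indicator of their $11\ell$-neighborhood on scale $\ell$ and call the result $\Theta_\ell$. It is smooth on scale $\ell$, equals one on their $10\ell$-neighborhood, and vanishes outside their $12\ell$-neighborhood. Put $\Theta_\ell:=1$ for $\ell>L$. Then $\Theta_\ell\le\Theta_{2\ell}$, and we define
\[
\varphi_v:=\sum_{\ell_*\le\ell\le L}(\Theta_{2\ell}-\Theta_\ell)\,\iota_\ell\ \in[0,1].
\]
A $v$-cylinder $Q$ of scale $\ell$ is \emph{used} if $(\Theta_{2\ell}-\Theta_\ell)\chi_Q$ does not vanish identically.

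\begin{lemma}\label{lem:surface}
\begin{enumerate}[i.]
\item Used cylinders are not active.
\item For each $v$, the number of used cylinders is $O(\#\cR_v+n^dL^{-1/4})$.
\item Let $\mathcal Q$ be the set of quiet cylinders which are used for some $v$. Then $\|\mathcal Q\|\lesssim\|\cR\|+n^dL^{-1/4}$.
\item Let $\gamma(z)$ be the Lebesgue measure of the set of $v$ for which $\varphi_v$ is not identically equal to $\mathbf 1\{U_L(z)>v\}$ on the Euclidean unit ball around $z$. Then $\av{\gamma}\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Ad i.:} Let $Q$ be used and of scale $\ell$. Then $Q\notin\cR_v$, since otherwise $\Theta_\ell=1$ on the support of $\chi_Q$. If $\ell=L$, this means that $Q$ is not active. If $\ell<L$, then $Q$ lies within distance $26\ell$ of a cylinder of $\cR_v$ of scale at most $2\ell$. So if $Q$ were active, it would extend a chain.

\textit{Ad ii.:} There are $O(Tn^dL^{-d-2})=O(n^dL^{-3/4})$ many $v$-cylinders of scale $L$. Let $\ell<L$. By Lemma~\ref{lem:chains}.ii, within distance $56\ell$ of a used cylinder of scale $\ell$ there are cylinders of $\cR_v$ of scale at most $2\ell$ whose scales add up to at least $\ell$. These balls have bounded overlap. So the number of used cylinders of scale $\ell$ is at most a constant times
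\begin{align}\label{eq:count}
\ell^{-1}\sum_{Q'\in\cR_v:\ \ell_{Q'}\le2\ell}\ell_{Q'} .
\end{align}
Now sum over $\ell$.

\textit{Ad iii.:} If $z$ lies in the body of a quiet cylinder $Q$ of scale $\ell$, then $|v_Q-U_\ell(z)|\lesssim\delta_\ell$ by \eqref{eq:A}. Hence the bodies of the quiet cylinders of one scale have bounded overlap, even when all levels are taken together. In particular, those of scale $L$ contribute $O(n^dL^{-3/4}L^{1/2})$. For $\ell<L$, the argument in ii.\ bounds the number of elements of $\mathcal Q$ of scale $\ell$ by \eqref{eq:count}, with $\cR$ in place of $\cR_v$. Multiply by $\ell^{1/2}$ and sum over $\ell$.

\textit{Ad iv.:} Suppose that $z$ is at distance more than $13L$ from $\cR_v$. Then $\varphi_v=\iota_L$ near $z$, and a $v$-cylinder of scale $L$ within distance $L$ of $z$ is not active. If this cylinder is not critical, then $v$ does not contribute to $\gamma(z)$. If it is quiet, then $|v-U_L(z)|\lesssim\delta_L$.

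By Lemma~\ref{lem:chains}.ii, the $13L$-neighborhood of $\cR_v$ has volume $O(L^{d+1}\sum_{Q\in\cR_v}\ell_Q)$. The integral of the last sum over $v$ is at most $\sum_{Q\in\cR}\ell_Q\delta_{\ell_Q}\le\|\cR\|$. Lemma~\ref{lem:chains}.i now gives $\av{\gamma}\lesssim\delta_L+L^{d+1}/T\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:mainproof}
Let $\sigma:=L^2$ and $\kappa:=\kappa_\sigma$. We write $\langle\cdot,\cdot\rangle$ for integration in time and summation over the lattice. Define
\[
K_v:=\big(\varphi_v\,(\eta-v)\big)*\kappa,\qquad G_{e,v}:=\big(\varphi_v\,(N_e-\bar w_e(v))\big)*\kappa,\qquad G_v:=\sum_ee\int_0^1G_{e,v}(\cdot-re)\,dr ,
\]
and put $m_v:=\partial_tK_v+\dv G_v$.

\begin{lemma}\label{lem:production}
We have $\E\int_0^1\|m_v\|_{L^1(W)}\,dv\lesssim n^d\bar\eps$.
\end{lemma}

\begin{proof}
Conservation of particles says that, pathwise,
\begin{align}\label{eq:continuity}
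\langle\eta-v,\partial_tg\rangle+\sum_e\langle N_e-\bar w_e(v),\nabla_eg\rangle=0
\end{align}
for every smooth $g$ with compact support in $(0,T)\times\T_n$. Let $f\in C_c^\infty(W)$ with $|f|\le1$, and put $\zeta:=f*\kappa$. Since $\sigma=L^2$, the function $\zeta$ is smooth on every scale. We apply \eqref{eq:continuity} to $g=\varphi_v\zeta$ and use the identity $\nabla_eg=\varphi_v\nabla_e\zeta+\zeta(\cdot+e)\nabla_e\varphi_v$. This gives
\begin{align}\label{eq:flux}
\int m_vf=\sum_e\langle N^v_e,\phi_e\rangle+\langle\eta-v,\phi_0\rangle,
\end{align}
where
\[
\phi_e:=\zeta(\cdot+e)\nabla_e\varphi_v,\qquad\phi_0:=\zeta\,\partial_t\varphi_v+\sum_e\bar w_e'(v)\phi_e .
\]
We split \eqref{eq:flux} by means of the partition of unity
\[
1=\Theta_{2\ell_*}+\sum_{Q\text{ used},\ \ell_Q\ge2\ell_*}(\Theta_{2\ell_Q}-\Theta_{\ell_Q})\chi_Q .
\]

Consider the piece which belongs to a cylinder $Q$ of scale $\ell$. Within distance $\ell$ of its support we have $\Theta_{\ell/2}=0$ and $\Theta_{4\ell}=1$. So in this region $\varphi_v$ is a convex combination of $\iota_{\ell/2},\iota_\ell,\iota_{2\ell}$, and it is smooth on scale $\ell$. If $Q$ is not critical, then $\varphi_v$ is constant there and the piece vanishes.

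If $Q$ is critical, then it is quiet by Lemma~\ref{lem:surface}.i. The piece of $\phi_e$ has the form $\ell^{-1}b^Q$ with $b\in C\cB$. The first-order terms in $\phi_0$ combine to $\zeta(\partial_t+a(v)\cdot\nabla)\varphi_v$. So the piece of $\phi_0$ has the form $\ell^{-2}b^Q$ with $b\in C\cB$. By \eqref{eq:current} and quietness, $Q$ contributes at most a constant times
\[
\ell^{-1}\big(X_Q(I_Q)+\ell^{d+2}\delta_\ell^2\big)+\ell^{-2}\big(\ell X_Q(I_Q)+\ell^{d+2}\delta_\ell\big)\lesssim\delta_\ell\ell^d .
\]
This bound does not depend on $f$. Moreover, $Q$ is a $v$-cylinder only for $v$ in an interval of length $\delta_\ell$. After integration over $v$, these pieces therefore contribute $O(\|\mathcal Q\|)$. By Lemmas~\ref{lem:surface}.iii and \ref{lem:chains}.i, this has expectation $O(n^d\bar\eps)$.

On the remaining piece, $\phi_0$ and $\phi_e$ are bounded. So it contributes $O(\|\cR_v\|+\cN(\cR_v))$, where $\cN(\cS)$ counts the displacements within a fixed distance of the centers of $\cS$. For deterministic $\cS$, Lemma~\ref{lem:exp}.ii gives $\Et e^{\cN(\cS)}\le e^{C\|\cS\|}$. By \eqref{eq:rooted},
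\[
\Et\exp\big(\cN(\cR_v)-(C+c_3)\|\cR_v\|\big)\le\exp(n^d/T).
\]
Lemmas~\ref{lem:exp}.i and \ref{lem:chains}.i now yield $\E\,\cN(\cR_v)\lesssim n^d\bar\eps$.
\end{proof}

\begin{lemma}\label{lem:identify}
We have
\[
\int_0^1\av{|K_v-(u-v)^+|+|G_v-\mathbf 1\{u>v\}(J(u)-J(v))|}\,dv\to0 .
\]
\end{lemma}

\begin{proof}
In the convolutions which define $K_v(z)$ and $G_{e,v}(z)$, replace $\varphi_v$ by the constant $\mathbf 1\{U_L(z)>v\}$. Let $\cN(z')$ count the displacements in the unit ball around $z'$. The error, integrated over $v$, is at most a constant times
\[
\sigma^{-d-1}\int_{|z'-z|\le2\sigma}(1+\cN(z'))\big(\gamma(z')+|U_L(z')-U_L(z)|\big)\,dz' .
\]
The second moments of $\cN(z')$ are bounded. So the average of this error tends to zero, by the Cauchy--Schwarz inequality and Lemmas~\ref{lem:surface}.iv and \ref{lem:classical}. After the replacement, the claim follows from Lemma~\ref{lem:classical}.
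\end{proof}

The component of the flux perpendicular to $\V$ is of diffusive order. Let $e^\perp$ be the orthogonal projection of $e$ onto $\V^\perp$. Put $N^\perp:=\sum_ee^\perp N_e$ and $\Gamma[\varphi]:=(\varphi N^\perp)*\kappa$.

\begin{lemma}\label{lem:transversal}
For $\varphi=\varphi_v$ and for $\varphi\equiv1$ we have $\av{|\Gamma[\varphi]|}\lesssim\sqrt{\bar\eps/T}$.
\end{lemma}

\begin{proof}
The local function $w^\perp:=\sum_ee^\perp w_e$ has mean zero under every $\mu_\rho$. So it is centered on a fixed cube which contains its support. By \eqref{eq:lsi1} and \eqref{eq:M}, we have $\sum_x|\nu(w^\perp\circ\tau_x)|^2\lesssim D(\nu)$. Lemma~\ref{lem:exp}.ii therefore gives
\[
\log\Et\exp\big(\lambda\langle N^\perp,b\rangle\big)\lesssim\lambda^2Tn^d
\]
for small $\lambda>0$ and every deterministic vector field with $|b|\le1$.

Let $\varphi$ be deterministic with values in $[0,1]$. Cover $W$ by $O(Tn^d\sigma^{-d-1})=O(n^dL^{-1/4})$ boxes of side $\sigma$. We expand the kernel as in \eqref{eq:fourier}, now rescaling both time and space by $\sigma$. The $L^1$ norm of $\Gamma[\varphi]$ on a box is then at most $C\sum_jp_j|\langle N^\perp,\varphi\,\tilde b_j\rangle|$, where the deterministic functions $|\tilde b_j|\le1$ vanish outside the tripled box. Convexity and a choice of signs, as in the proof of Proposition~\ref{prop:cost}, give
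\[
\log\Et\exp\big(\lambda\|\Gamma[\varphi]\|_{L^1(W)}\big)\lesssim\lambda^2Tn^d+n^dL^{-1/4}.
\]

The function $\varphi_v$ is determined by $\cR_v$ and by one bit for each used cylinder. By Lemma~\ref{lem:surface}.ii and \eqref{eq:rooted}, the same bound therefore holds for the exponential moment of
\[
\lambda\|\Gamma[\varphi_v]\|_{L^1(W)}-C\|\cR_v\| .
\]
In both cases, Lemmas~\ref{lem:exp}.i and \ref{lem:chains}.i give $\lambda\,\E\|\Gamma[\varphi]\|_{L^1(W)}\lesssim n^d(\lambda^2T+\bar\eps)$. Take $\lambda=\sqrt{\bar\eps/T}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $S(0)=S'(0)=0$. Then
\[
S(u)=\int_0^1S''(v)(u-v)^+dv,\qquad q_S(u)=\int_0^1S''(v)\mathbf 1\{u>v\}(J(u)-J(v))\,dv .
\]
Let $K$, $G$ and $\tilde m$ be the integrals of $K_v$, $G_v$ and $m_v$ against $S''(v)\,dv$. Then $\partial_tK+\dv G=\tilde m$, and Lemmas~\ref{lem:production} and \ref{lem:identify} give
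\[
T\av{|\tilde m|}\lesssim\|S''\|_\infty\bar\eps,\qquad\av{|(K,G)-(S(u),q_S(u))|}\to0 .
\]
For $S(u)=u$ the same holds with $\tilde m=0$, if we take $v=0$ and replace $\varphi_v$ by $1$. Constant $S$ is trivial. By linearity, this proves the theorem when $\V=\R^d$.

In general, let $G=G^\parallel+G^\perp$ be the decomposition along $\V\oplus\V^\perp$, and assume $\|S\|_{C^2}\le1$. Since $\sum_ee^\perp\bar w_e=0$, we have $\sum_ee^\perp G_{e,v}=\Gamma[\varphi_v]$. Moreover,
\[
\int_0^1G_{e,v}(\cdot-re)\,dr=G_{e,v}-e\cdot\nabla\int_0^1(1-r)\,G_{e,v}(\cdot-re)\,dr .
\]
Hence $G^\perp=\Gamma+\dv\Gamma'$, where $\av{|\Gamma|}\lesssim\sqrt{\bar\eps/T}$ by Lemma~\ref{lem:transversal}, and where the matrix field $\Gamma'$ satisfies $\av{|\Gamma'|}\lesssim1$. We convolve in space with $\bar\omega:=\omega_{\vartheta\sqrt T}$ and put
\[
R:=(S(u),q_S(u))-(K,G^\parallel)*\bar\omega,\qquad m:=(\tilde m-\dv G^\perp)*\bar\omega .
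\]
Then \eqref{eq:main} holds, and $R$ takes values in $\R\times\V$. Lemma~\ref{lem:classical}.i gives $\limsup\av{|R|}\lesssim\vartheta\sqrt\eps$. Finally,
\[
T\av{|m|}\lesssim\bar\eps+\vartheta^{-1}\sqrt{\bar\eps}+\vartheta^{-2}\lesssim\bar\eps+\vartheta^{-2}. \qedhere
\]
\end{proof}

\subsection{Proofs of Corollary \ref{cor:twoblock} and Theorem \ref{thm:euler}}\label{sec:euler}
We need a velocity averaging lemma in the spirit of \cite{LPT,PS}. Since our functions are random, we include the short proof.

\begin{lemma}[Averaging lemma]\label{lem:averaging}
Let $\V\ne\{0\}$, let $O\subset\R\times\V$ be open, and let $u_j:O\to[0,1]$ be random functions. Suppose that for every polynomial $S$, every relatively compact open $O'\subset O$ and every $\beta>0$ we can write
\[
\partial_\tau S(u_j)+\dv q_S(u_j)=\dv_{\tau,y}R_j+m_j\quad\text{on }O',
\]
with $\limsup_j\E\|R_j\|_{L^1(O')}\le\beta$ and $\limsup_j\E\|m_j\|_{L^1(O')}<\infty$. Then $(u_j)$ is tight in $L^1_{\rm loc}(O)$.
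\end{lemma}

\begin{proof}
Let $p:=1+\dim\V\ge2$, fix $\chi\in C_c^\infty(O)$, and put
\[
Y_j^S:=(-\Delta)^{-1/2}\dv_{\tau,y}\big(\chi S(u_j),\chi q_S(u_j)\big).
\]
These functions are uniformly bounded in $L^4$, and they are uniformly $O(|z|^{-p})$ at infinity. By assumption, $Y_j^S$ is the sum of two terms. The first consists of Riesz transforms of $\chi R_j$, and its weak $L^1$ norm has expectation $O(\beta)$. The second is the convolution of $|z|^{1-p}$ with a function of fixed compact support and bounded expected $L^1$ norm. Its increments under a small shift $z'$ are therefore small in $L^1_{\rm loc}$, in expectation. So $Y^S_j(\cdot+z')-Y^S_j$ tends to zero locally in measure, as $j\to\infty$ and then $z'\to0$. By the uniform bounds, it also tends to zero in mean square. Consequently
\begin{align}\label{eq:highfreq}
\lim_{r\to\infty}\limsup_j\E\int_{|\xi|>r}|\widehat{Y_j^S}(\xi)|^2\,d\xi=0 .
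\end{align}

For $\xi=(\xi_0,\xi')\in\R\times\V$ with $\xi\ne0$, let $P(\xi,v):=(\xi_0+a(v)\cdot\xi')/|\xi|_2$. As a polynomial in $v$ this is non-zero. Otherwise $\xi_0\rho+\xi'\cdot J(\rho)$ would vanish identically, which gives $\xi_0=0$ at $\rho=1$ and then $\xi'=0$. Let $\beta>0$. By Dini's theorem, the function $g:=P/(P^2+\lambda)$ satisfies
\[
\sup_\xi\int_0^1|1-Pg|^2\,dv<\beta
\]
for small $\lambda>0$. By uniform approximation, we can replace $g$ by a finite sum $\sum_i\alpha_i(\xi)S_i'(v)$, with bounded $\alpha_i$ and with polynomials $S_i$ vanishing at $0$. With $f_v:=\chi\mathbf 1\{u_j>v\}$ we obtain
\[
|\widehat{\chi u_j}|\le\Big|\int_0^1(1-Pg)\hat f_v\,dv\Big|+\sum_i|\alpha_i|\,|\widehat{Y_j^{S_i}}| .
\]
The first term has $L^2$ norm $O(\sqrt\beta)$. So \eqref{eq:highfreq} holds for $\chi u_j$, and this implies tightness in $L^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:twoblock}]
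We may assume $\V\neq\{0\}$. Let $X$ be uniform on $\T_n$ and independent of the process. For $(\tau,y)\in(0,1)\times\V$ put $\tilde u(\tau,y):=u(T\tau,X+Ty)$. All derivatives in \eqref{eq:main} are taken along $\R\times\V$, so this equation restricts to almost every translate of $\R\times\V$. By Theorem~\ref{thm:main} with small $\vartheta$, and by Lemma~\ref{lem:averaging}, the fields $\tilde u$ are tight in $L^1_{\rm loc}$. Translations are equicontinuous on compact subsets of $L^1_{\rm loc}$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:euler}]
\textit{Ad i.:} Apply Theorem~\ref{thm:main} with $T=\tau_0n$ for arbitrary $\tau_0>0$. After rescaling, Lemma~\ref{lem:averaging} applies to the periodic extensions of $u^n$. Since $u^n$ is bounded, times near $0$ play no role.

\textit{Ad ii.:} Write the conservation law \eqref{eq:continuity} with $v=0$, including the boundary term at time $0$, for $g=\zeta(\cdot/n)$ with a smooth compactly supported $\zeta$. After division by $n^d$, the measures $\eta$ and $N_e$ may be replaced by their convolutions with $\kappa_\sigma$. By Lemma~\ref{lem:classical}.ii, these may be replaced by $u^n$ and $\bar w_e(u^n)$. By i., we can pass to the limit in the nonlinear term $J(u^n)$.

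\textit{Ad iii.:} Along a further subsequence, the non-increasing functions $n^{-d}H(\nu_{n\tau})$ converge pointwise to a function $h(\tau)$. By i.\ and Lemma~\ref{lem:classical}.iii, $h(\tau)=\E\int s(u(\tau,y))\,dy$ for almost all $\tau$. Apply the last assertion of Theorem~\ref{thm:main} on the time interval $[n\tau_1,n\tau_2]$ and pass to the limit. For any finite family of functions $\zeta_i\in C_c^\infty((\tau_1,\tau_2)\times\T_1)$ with $|\zeta_i|\le1$ we get
\[
\E\max_i\Big|\iint S(u)\partial_\tau\zeta_i+q_S(u)\cdot\nabla\zeta_i\Big|\le C\|S''\|_\infty\big(h(\tau_1)-h(\tau_2)\big).
\]
Let the family increase to a countable dense set. Since $0\le h\le\log2$, this proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:basin}}\label{sec:basin}
We begin with a rigidity statement for solutions which produce no entropy.

\begin{lemma}\label{lem:liouville}
Let $\tilde u:(1,\infty)\times\V\to[0,1]$ be a random function whose law is invariant under shifts in $\V$. Suppose that $\partial_\tau S(\tilde u)+\dv q_S(\tilde u)=0$ almost surely for all polynomials $S$. Then almost surely $\tilde u(\tau,y)$ does not depend on $y$.
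\end{lemma}

\begin{proof}
The assumption means that $(\partial_\tau+a(v)\cdot\nabla)\mathbf 1\{\tilde u>v\}=0$ for all $v$ in a set of full measure. For these $v$ we have
\[
\mathbf 1\{\tilde u(1+r,y)>v\}=\chi_v(y-ra(v))
\]
with a stationary field $\chi_v$. The mean $p(v)$ of $\chi_v$ is non-increasing in $v$. Let $\mathsf d_v(z)$ be the mean of $|\chi_v(\cdot+z)-\chi_v|$. This is an even and subadditive function of $z\in\V$.

Let $v'<v$. Since the level sets are nested at all times,
\[
\chi_v\big(\cdot-r(a(v)-a(v'))\big)\le\chi_{v'}\qquad\text{for all }r\ge0 .
\]
Hence $\mathsf d_v\le2(p(v')-p(v))$ on the whole line $\R\,(a(v)-a(v'))$.

Since $J$ is a polynomial with $J(0)=J(1)=0$, the vectors $a(v)-a(v')$ span $\V$ when $v'$ runs through any infinite set. Let $v$ be a continuity point of $p$. Choosing a basis of such vectors with $v'$ arbitrarily close to $v$, we find $\mathsf d_v\equiv0$. So $\chi_v$ is constant in space for almost all $v$.
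\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:basin}]
By the ergodic decomposition we may assume that $\nu$ is ergodic, with density $\rho$. Let $t_j\to\infty$ be such that $\nu P_{t_j}$ converges to some $\nu^*$. We have to show that $\nu^*=\mu_\rho$. We run the process on the torus of side $n=\lceil t_j^2\rceil$, starting from the marginal of $\nu$ on $\{0,\dots,n-1\}^d$. Let $X$ be an independent uniform point of $\T_n$.

\medskip\noindent
\textit{Step 1: A time window with small entropy loss.}
Let $M_j:=\log t_j$. The number of intervals $[M_j^i,M_j^{i+1}]\subset[0,t_j]$ with $i\ge1$ tends to infinity, and the total relative entropy loss per site is at most $\log2$. So there are $r_j\to\infty$ with $M_jr_j\le t_j$ such that the loss per site on $[r_j,M_jr_j]$ tends to zero. Let $u:=U_k$ with $k=\lceil r_j^{1/4}\rceil$. For each fixed $M$, the process on $[r_j,Mr_j]$ defines an Euler sequence with $\eps=0$. We write $\E_j$ for the expectation combined with the average over $t\in[r_j,2r_j]$.

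\medskip\noindent
\textit{Step 2: The density is constant over large distances.}
Fix $K\ge1$. Let $g_j$ be a fixed smooth, even, compactly supported probability density on $\R^d$, dilated by $Kr_j$ along $\V$ and by $K\sqrt{r_j}$ along $\V^\perp$. We claim that
\begin{align}\label{eq:flat}
\E_j\,|u(t,X)-(u*g_j)(t,X)|\to0 .
\end{align}
Shifts of order $\sqrt{r_j}$ are negligible by Lemma~\ref{lem:classical}.i, because $\eps=0$. This settles the case $\V=\{0\}$.

Otherwise, consider $\tilde u_j(\tau,y):=u(r_j\tau,X+r_jy)$ on $(1,\infty)\times\V$. These fields are stationary in $y$. As in the proof of Corollary~\ref{cor:twoblock}, they are tight in $L^1_{\rm loc}$. Since $\eps=0$, the remainder $R$ in Theorem~\ref{thm:main} vanishes in the limit for every $\vartheta$. Letting $\vartheta\to\infty$ shows that each limit point satisfies the assumptions of Lemma~\ref{lem:liouville}. So shifts of order $r_j$ along $\V$ are negligible as well, and \eqref{eq:flat} follows.

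\medskip\noindent
\textit{Step 3: The constant equals $\rho$.}
Let $\sigma$ and $\Gamma[1]$ be defined as in Section~\ref{sec:mainproof} for $T=3r_j$, and put $\bar g:=g_j*\omega_\sigma$. By Lemma~\ref{lem:classical}.i, we may replace $(u*g_j)(t,X)$ in \eqref{eq:flat} by
\[
Z_t:=\sum_x\bar g(x-X)\eta_t(x).
\]
By the mean ergodic theorem, and since $r_j=o(n)$, we have $\E|Z_0-\rho|\to0$. For $r_j\le t\le2r_j$ we write
\[
Z_t-Z_0=\sum_{e,x}\nabla_e\bar g(x-X)\,N_e([0,t],x)
\]
and expand $\nabla_e\bar g$ to first order. The second derivatives of $\bar g$ have $L^1$ norm $O(1/(K^2r_j))$, and its derivatives along $\V$ have $L^1$ norm $O(1/(Kr_j))$. So these terms contribute $O(1/K)$ in the mean.

What remains is $\sum_x\nabla\bar g(x-X)\cdot N^\perp([0,t],x)$. Up to the contribution of time intervals of total length $O(\sqrt{r_j})$, this equals
\[
\int_{\sqrt T}^t\int\nabla g_j(y-X)\cdot\Gamma[1](t',y)\,dy\,dt' .
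\]
We have $\|\nabla g_j\|_{L^1}\lesssim1/(K\sqrt{r_j})$. So the short time intervals contribute $O(1/K)$ in the mean, and by Lemma~\ref{lem:transversal} the integral does too. Together with \eqref{eq:flat}, this shows that $\limsup_j\E_j|u(t,X)-\rho|\lesssim1/K$. Since $K$ was arbitrary, the limit is zero.

\medskip\noindent
\textit{Step 4: Conclusion.}
By Step 3 and Lemma~\ref{lem:classical}.iii, the average of $n^{-d}H(\nu_t)$ over $[r_j,2r_j]$ tends to $s(\rho)$. Since $H(\nu_t)$ is non-increasing,
\[
\limsup_jn^{-d}H(\nu_{t_j})\le s(\rho).
\]
Fix a cube $\Lambda$, and cover all but $o(n^d)$ sites of the torus by disjoint translates of $\Lambda$. By finite speed of propagation, and since $t_j=o(n)$, the marginals of $\nu_{t_j}$ on all but a vanishing fraction of these translates converge uniformly to the marginal $\nu^*_\Lambda$. Relative entropy with respect to a product measure is superadditive. So the relative entropy of $\nu^*_\Lambda$ with respect to the uniform measure is at most $|\Lambda|s(\rho)$.

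On the other hand, all one-site marginals of $\nu^*$ have mean $\rho$, because the density is conserved. Among the laws with these marginals, the product measure is the only one whose relative entropy does not exceed $|\Lambda|s(\rho)$. Hence $\nu^*=\mu_\rho$.
\end{proof}

\end{document}
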